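\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}

\title{Berry--Esseen bounds and weak convergence rates for the KPZ limit of the weakly asymmetric exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This article determines how fast the weakly asymmetric simple exclusion process with lattice spacing $\eps$ approaches the KPZ equation. For near-equilibrium initial data, including flat and stationary data, we prove that the joint distribution function of the heights at finitely many points differs from its KPZ counterpart by $O(\eps^{1/2-\kappa})$ for every $\kappa>0$, and that the exponent $1/2$ is optimal. For smooth test functions we obtain the smaller error $O(\eps\log(1/\eps))$. The proof rests on bounds for the derivatives of the transition semigroup of the stochastic heat equation in which the directions are measured in a weak norm. In such a norm the consistency error of the particle system is small, although it is of order one pointwise.
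\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the speed at which the weakly asymmetric simple exclusion process (WASEP) approaches the Kardar--Parisi--Zhang (KPZ) equation. The convergence itself was proved by Bertini \& Giacomin~\cite{BG} in 1997. It is the basic instance of weak KPZ universality, and it has since been extended and reproved in many ways (see, e.g., Sasamoto \& Spohn~\cite{SS}, Amir et al.~\cite{ACQ}, Gon\c{c}alves \& Jara~\cite{GJ}, Dembo \& Tsai~\cite{DT}, Corwin et al.~\cite{CST,CGST}, Gubinelli \& Perkowski~\cite{GP}, Yang~\cite{Yang}, and Huang et al.~\cite{HMW}). These works prove limit theorems. To our knowledge, no rate of convergence has been known in the Bertini--Giacomin theorem for general initial data. Theorem~\ref{thm:intro} provides one, with the optimal exponent in the Kolmogorov distance.

The theorem is stated in the following terms. Let $\eps\in(0,1/2]$ and $\lambda=\sqrt\eps$. The WASEP height function is the Markov process $\sH^\eps$ on the set of functions $\sH\colon\Z\to\Z$ with $|\sH(j+1)-\sH(j)|=1$ in which every local minimum rises by $2$ at rate $e^{-\lambda}/2$ and every local maximum drops by $2$ at rate $e^{\lambda}/2$. For $x\in\eps\Z$ put
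\begin{equation}\label{eq:Z}
Z^\eps_t(x)=\exp\!\big(\lambda\,\sH^\eps_{t/\eps^2}(x/\eps)+(\cosh\lambda-1)\,t/\eps^2\big),
\end{equation}
and extend $Z^\eps_t$ to $\R$ by linear interpolation. Thus $\log Z^\eps$ is the rescaled and centered height. The Hopf--Cole solution of the KPZ equation is $\log\cZ$, where $\cZ$ solves the stochastic heat equation
\begin{equation}\label{eq:SHE}
\partial_t\cZ=\tfrac12\partial_x^2\cZ+\cZ\,\xi
\end{equation}
with a space-time white noise $\xi$. We write $\|\cdot\|_q$ for the norm of $L^q(\P)$, and $\nu(f)$ for the integral of $f$ against a measure $\nu$.

\begin{theorem}\label{thm:intro}
Let $T,R\in(0,\infty)$ and $d\in\N$. Assume that for every $q\ge2$ there is $a\in(0,\infty)$ such that, for all $\eps\in(0,1/2]$ and $x,y\in\eps\Z$,
\begin{equation}\label{eq:init}
\begin{split}
\|Z^\eps_0(x)\|_q+\|1/Z^\eps_0(x)\|_q&\le a\,e^{a|x|},\\
\|Z^\eps_0(x)-Z^\eps_0(y)\|_q&\le a\,|x-y|^{1/2}e^{a(|x|+|y|)}.
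\end{split}
\end{equation}
Let $\cZ^\eps$ solve~\eqref{eq:SHE} with initial value $Z^\eps_0$ and an independent noise. Then
\begin{enumerate}[(i)]
\item\label{it:BE} for all distinct $x_1,\dots,x_d\in[-R,R]$ and all $\kappa>0$ there is $C<\infty$ such that, for all $\eps$,
\begin{equation}
\sup_{r\in\R^d}\Big|\P\big(\forall i\colon\log Z^\eps_T(x_i)\le r_i\big)-\P\big(\forall i\colon\log\cZ^\eps_T(x_i)\le r_i\big)\Big|\le C\eps^{1/2-\kappa},
\end{equation}
\item\label{it:lower} there is $c>0$ such that, for all $\eps$,
\begin{equation}
\sup_{r\in\R}\big|\P(\log Z^\eps_T(0)\le r)-\P(\log\cZ^\eps_T(0)\le r)\big|\ge c\,\eps^{1/2},
\end{equation}
\item\label{it:smooth} there is $C<\infty$ such that, for all $\eps$, all vectors $\nu=(\nu^1,\dots,\nu^d)$ of signed measures on $[-R,R]$ of total variation at most $1$, and all $\varphi\in C^4(\R^d)$ whose derivatives of orders $1$ to $4$ are bounded by $1$,
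\begin{equation}
\big|\E\varphi(\nu(Z^\eps_T))-\E\varphi(\nu(\cZ^\eps_T))\big|\le C\eps\log(1/\eps),
\end{equation}
and
\item\label{it:examples} condition~\eqref{eq:init} holds for flat data, $\sH^\eps_0(j)=j\bmod2$, and for stationary data, where $\sH^\eps_0$ is a two-sided simple random walk vanishing at $0$. In these cases items~\eqref{it:BE} and~\eqref{it:lower} also hold with $\cZ^\eps$ replaced by the solution of~\eqref{eq:SHE} started from $1$ and from $e^B$, respectively, where $B$ is a two-sided standard Brownian motion.
\end{enumerate}
\end{theorem}

Condition~\eqref{eq:init} is of the near-equilibrium type used in~\cite{BG}. Theorem~\ref{thm:intro} collects Theorems~\ref{thm:smooth} and~\ref{thm:BE} and Corollary~\ref{cor:examples} below. Items~\eqref{it:BE} and~\eqref{it:lower} identify the Berry--Esseen exponent as $1/2$. Item~\eqref{it:smooth} covers point values as well as spatial averages, and it shows that smooth statistics converge at essentially twice this order. We do not remove the factor $\eps^{-\kappa}$ in item~\eqref{it:BE}, we prove no lower bound in item~\eqref{it:smooth}, and step initial data are not covered. Corrections of order $\eps$ do occur in the model: for stationary data a direct computation gives $\E\log Z^\eps_T(0)=-T/24-\eps T/360+O(\eps^2)$.

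The closest quantitative results we know are of two kinds. Gess \& Konarovskyi~\cite{GK} compare generators to obtain a rate for the symmetric exclusion process, whose fluctuation limit is Gaussian. The Lindeberg principle for polynomial chaos (Mossel et al.~\cite{MOO}, Caravenna et al.~\cite{CSZ}) gives error bounds for models with independent disorder, such as directed polymers. It does not apply to the exclusion process. The conditional variance of the noise in that process is about twice the limiting value at local extrema of the height and zero at all other sites.

The idea that overcomes this difficulty comes from Andersson et al.~\cite{AHJK}. They express the derivatives of the solution of an infinite dimensional Kolmogorov equation through derivative processes. They then show that these derivatives remain bounded, up to an integrable singularity in time, when the directions are measured in norms of negative order. Consequently the consistency error of an approximation only has to be small in a weak norm; see also Debussche~\cite{Deb} and Br\'ehier \& Debussche~\cite{BD}. The theorems of~\cite{AHJK} cannot be quoted here, because the noise coefficient in~\eqref{eq:SHE} is not Hilbert--Schmidt and we need Dirac masses as directions. We derive the required bounds from the Green's function of~\eqref{eq:SHE}, and in Lemma~\ref{lem:smoothing} we extend them to approximate indicator functions. The matching consistency estimate is Lemma~\ref{lem:defect}: after smoothing by the heat kernel in both variables, the covariance of the particle noise is correct up to $O(\eps\log(1/\eps))$.

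Several classical devices enter as well. The transform~\eqref{eq:Z} is due to G\"artner~\cite{Gar}. Lemma~\ref{lem:expansion} combines Lindeberg's replacement method with a perturbed test function in the sense of Papanicolaou et al.~\cite{PSV}. The self-improving inequality in the proof of Theorem~\ref{thm:BE} follows a standard pattern, used for martingales by Bolthausen~\cite{Bol}. Lemma~\ref{lem:defect} takes the place of the key estimate of~\cite{BG}. It uses the evolution equation of $(Z^\eps)^2$, which is related to the two-particle duality used for the same purpose in~\cite{CGST}.

\subsection{Notation}

Let $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/(2t)}$, and let $P_t$ be convolution with $p_t$. Sums over $x$ run over $\eps\Z$. We put $\chi_x(y)=\max\{0,1-|y-x|/\eps\}$ and
\[
\Delta_\eps f(x)=\eps^{-2}\big(f(x+\eps)-2f(x)+f(x-\eps)\big).
\]
If $g$ is an $\R^d$-valued measure on $\R$ and $\Gamma$ is a function on $\R^j$, then $g^{\otimes j}(\Gamma)\in(\R^d)^{\otimes j}$ is the integral of $\Gamma$ against the $j$-fold product of $g$. A dot denotes full contraction of tensors. Inequalities between vectors are meant componentwise.

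Constants $C$ and $a$ may change from line to line. They may depend on $T,R,d$, on exponents such as $q$ and $\kappa$, on the constants in the hypotheses, and on the points $x_1,\dots,x_d$ when these are present. They do not depend on $\eps$, on time or space variables, on $\nu$, or on the parameters $r,\theta$ of Section~\ref{sec:regularity}.

Let $X(z)$ be a random variable with spatial arguments $z\in\R^l$, $l\ge0$, and let $c\ge0$ be deterministic. We write
\begin{equation}
X=\cO(c)\quad\text{if for every $q\ge2$ there is $a$ with}\quad\|X(z)\|_q\le a\,c\,e^{a|z|}.
\end{equation}
Such bounds can be multiplied, and they are preserved by conditional expectations. They are also preserved by heat kernels. Indeed, for $0<u\le CT$ and $l\ge0$, the function
\[
w\mapsto p_u(y-w)\big(1+|y-w|/\sqrt u\big)^le^{a|w|}
\]
has integral at most $Ce^{a|y|}$ and supremum at most $Cu^{-1/2}e^{a|y|}$. For $u\ge\eps^2$ the bound on the integral also holds for the Riemann sum $\eps\sum_x$. We use these facts without comment.

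\subsection{Setting}\label{sec:setting}

For the rest of the article we assume the hypotheses of Theorem~\ref{thm:intro}, write $Z=Z^\eps$, and put $\omega=\eps\log(1/\eps)$.

\emph{The particle system.} We construct the process from Poisson clocks $N^\pm(x)$, $x\in\eps\Z$, of rates $\rho^\pm=e^{\mp\lambda}/(2\eps^2)$. The clocks are independent of each other and of $Z_0$. Let $\tilde N^\pm(x)$ be their compensated versions, and let $(\cF_t)$ be the filtration generated by $Z_0$ and the clocks. Put $J^+_t(x)=(e^{2\lambda}-1)Z_{t-}(x)$ if $x$ is a local minimum at time $t-$, put $J^-_t(x)=(e^{-2\lambda}-1)Z_{t-}(x)$ if it is a local maximum, and put $J^\pm_t(x)=0$ otherwise. At a minimum, a maximum, and a slope, the drift of $Z(x)$ equals $\eps^{-2}Z(x)$ times $e^\lambda-1$, $e^{-\lambda}-1$, and $\cosh\lambda-1$, respectively. Hence
\begin{equation}\label{eq:Gartner}
dZ_t(x)=\tfrac12\Delta_\eps Z_t(x)\,dt+dM_t(x),\qquad dM_t(x)=\sum_\pm J^\pm_t(x)\,d\tilde N^\pm_t(x).
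\end{equation}
The martingales $M(x)$ are orthogonal, and $d\langle M(x)\rangle_t=\eps^{-1}b_t(x)\,dt$ with $b=\eps\sum_\pm\rho^\pm(J^\pm)^2$. We have the pathwise bounds
\begin{equation}\label{eq:pathwise}
\begin{gathered}
|J^\pm_t|\le C\sqrt\eps\,Z_{t-},\qquad b_t\le CZ_{t-}^2,\\
|Z_t'|\le C\eps^{-1/2}Z_t,\qquad|\Delta_\eps Z_t|\le C\eps^{-3/2}Z_t .
\end{gathered}
\end{equation}
We compare $Z$ with the field that has the same noise but the continuum heat flow:
\begin{equation}
Y_t=P_tZ_0+\sum_x\int_0^tP_{t-s}\chi_x\,dM_s(x),\qquad D_t=Z_t-Y_t .
\end{equation}

\emph{The stochastic heat equation.} Let $\xi$ be independent of the particle system. Let $G(s,y;t,x)$, $s<t$, be the Green's function of~\eqref{eq:SHE}, and put $G_{s,t}f(x)=\int G(s,y;t,x)f(y)\,dy$. Thus $\cZ^\eps_t=G_{0,t}Z_0$. We use the following known facts.
\begin{enumerate}[(G1)]
\item $G$ is continuous and positive, $G(s,y;t,x)$ depends only on the noise in $[s,t]$, and $G_{s,t}=G_{v,t}G_{s,v}$ for $s<v<t$. Moreover,
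\[
G(s,y;t,x)=p_{t-s}(x-y)+\int_s^t\!\!\int p_{t-v}(x-w)\,G(s,y;v,w)\,\xi(dv,dw).
\]
See~\cite{AKQ,AJRS}.
\item The law of $G(s,y;t,x)/p_{t-s}(x-y)$ depends only on $t-s$. Each of its positive moments is bounded uniformly in $t-s\le T$ (see~\cite{AKQ,AJRS}), and all of its negative moments are finite (see~\cite{MF}).
\item $G(s,y;t,x)$ is Malliavin differentiable in every $L^q$. Its derivative at $(v,w)$, $s<v<t$, is $G(s,y;v,w)\,G(v,w;t,x)$. This is seen by differentiating the chaos series term by term.
\end{enumerate}
Given $\nu$ as in item~\eqref{it:smooth} of Theorem~\ref{thm:intro}, we put
\begin{equation}
g_t(f)=\nu(G_{t,T}f)\quad(t<T),\qquad g_T=\nu .
\end{equation}
For $t<T$ we denote the density of the random measure $g_t$ by $g_t(y)$.

\emph{The time grid.} Let $n=\lceil T/\eps^2\rceil$ and $h=T/n$, so that $\eps^2/C\le h\le\eps^2$. Put
\begin{equation}
t_k=kh,\qquad\tau_k=T-t_k,\qquad\sigma_k=h^{1/2}\tau_k^{-1/4}\quad(k<n).
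\end{equation}
Then $\sigma_k\le\sqrt\eps$ and $\int_{t_k}^{t_{k+1}}(T-s)^{-1/2}\,ds\le2\sigma_k^2$. The noise in one step of the two evolutions is described by
\begin{equation}
\mu_k=Y_{t_{k+1}}-P_hY_{t_k},\qquad\cN_k=G_{t_k,t_{k+1}}-P_h,\qquad\bar\mu_k=\cN_kY_{t_k}.
\end{equation}
The accumulated covariance defect is the random field on $\R^2$ defined by $\Omega_0=0$ and
\begin{equation}\label{eq:Omega}
\Omega_{k+1}=P_h^{\otimes2}\Omega_k+\Lambda_k,\qquad\Lambda_k=\E[\mu_k\otimes\mu_k-\bar\mu_k\otimes\bar\mu_k\mid\cF_{t_k}].
\end{equation}
Note that $\Omega_{k+1}$ is $\cF_{t_k}$-measurable.

\section{Some auxiliary results for stochastic integrals}

\begin{lemma}[Poisson integrals]\label{lem:Poisson}
Let $q\ge2$ and $0\le s_0\le s_1\le T$. Then
\begin{enumerate}[(i)]
\item\label{it:K1} for predictable $f^\pm_s(x)$, with $\bar f_s(x)=\max_\pm\|f^\pm_s(x)\|_q$,
\[
\Big\|\sum_{x,\pm}\int_{s_0}^{s_1}f^\pm_s(x)\,d\tilde N^\pm_s(x)\Big\|_q\le C\Big(\eps^{-2}\int_{s_0}^{s_1}\sum_x\bar f_s(x)^2\,ds\Big)^{1/2}+C\sup_{s,x}\bar f_s(x),
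\]
and
\item\label{it:K2} if $\|Z_s(y)\|_q\le\Phi(s)e^{a|y|}$ and $\gamma_s(w)$ is a random field independent of the particle system, then, with $\bar\gamma_s(w)=\Phi(s)e^{a|w|}\|\gamma_s(w)\|_q$,
\[
\Big\|\sum_x\int_{s_0}^{s_1}\!\Big(\int\gamma_s\chi_x\Big)dM_s(x)\Big\|_q\le C\Big(\int_{s_0}^{s_1}\!\!\int\bar\gamma_s^2\,dw\,ds\Big)^{1/2}+C\sqrt\eps\,\sup_{s,x}\int\bar\gamma_s\chi_x .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Denote the integral in item~\eqref{it:K1} by $I$. Kunita's inequality \cite[Theorem~4.4.23]{App} states that
\[
\E|I|^q\le C\,\E\Big(\int\sum_{x,\pm}\rho^\pm|f^\pm|^2\,ds\Big)^{q/2}+C\,\E\int\sum_{x,\pm}\rho^\pm|f^\pm|^q\,ds .
\]
Put $V=\eps^{-2}\int\sum_x\bar f^2\,ds$. By Minkowski's inequality the right side is at most $CV^{q/2}+CV(\sup\bar f)^{q-2}$. Young's inequality gives item~\eqref{it:K1}.

For item~\eqref{it:K2}, add $\gamma$ to the initial $\sigma$-algebra and take $f^\pm=J^\pm\int\gamma\chi_x$. By~\eqref{eq:pathwise} we have $\bar f_s(x)\le C\sqrt\eps\int\bar\gamma_s\chi_x$. The Cauchy--Schwarz inequality gives $\sum_x(\int\bar\gamma_s\chi_x)^2\le\eps\int\bar\gamma_s^2$, and the claim follows.
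\end{proof}

For $v<t\le T$ put $\gamma^t_v(w)=g_t(p_{t-v}(\cdot-w))$. By (G2) and Minkowski's inequality, $\|\gamma^t_v(w)\|_q\le C\sum_i\int p_{T-v}(y-w)\,|\nu^i|(dy)$. Hence, for all $q$ and $a$,
\begin{equation}\label{eq:gamma}
\int\|\gamma^t_v(w)\|_q\,e^{a|w|}\,dw\le C,\qquad\sup_w\|\gamma^t_v(w)\|_q\,e^{a|w|}\le C(T-v)^{-1/2}.
\end{equation}

\begin{lemma}[One step of the stochastic heat equation]\label{lem:step}
Let $f=\cO(1)$ and $\Gamma=\cO(1)$ be random fields on $\R$ and $\R^2$ which are independent of $\xi$. Let $k<n$ and $g=g_{t_{k+1}}$. Then
\begin{enumerate}[(i)]
\item\label{it:S1} $G_{s,t}f=\cO(1)$ and $(G_{s,t}-P_{t-s})f=\cO((t-s)^{1/4})$ for $0\le s<t\le T$,
\item\label{it:S2} $g(\cN_kf)=\cO(\sigma_k)$,
\item\label{it:S3} $g^{\otimes2}((\cN_k\otimes P_h)\Gamma)$ and $g^{\otimes2}((P_h\otimes\cN_k)\Gamma)$ are $\cO(\sigma_k)$, and
\item\label{it:S4} $g^{\otimes2}((\cN_k\otimes\cN_k)\Gamma)=\cO(\sigma_k^2)$.
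\end{enumerate}
\end{lemma}

\begin{proof}
Item~\eqref{it:S1} follows from (G1), (G2), and the inequalities of Minkowski and Burkholder--Davis--Gundy (BDG).

Write $s=t_k$, $t=t_{k+1}$, and $\gamma=\gamma^t$. Add $f$, $\Gamma$, and the noise after time $t$ to the initial $\sigma$-algebra. Then
\[
I_u(y)=\int_s^u\!\!\int\gamma_v(w)\,G(s,y;v,w)\,\xi(dv,dw),\qquad u\in[s,t],
\]
is a martingale for each $y$. Put $I_u(f)=\int I_u(y)f(y)\,dy$. By (G1) and the stochastic Fubini theorem,
\[
I_u(f)=\int_s^u\!\!\int\gamma_v(w)\,G_{s,v}f(w)\,\xi(dv,dw),\qquad I_t(f)=g(\cN_kf).
\]
By~\eqref{eq:gamma},
\begin{equation}\label{eq:gamma2}
\int_s^t\!\!\int\|\gamma_v(w)\|_q^2\,e^{a|w|}\,dw\,dv\le C\sigma_k^2 .
\end{equation}
So BDG gives $I_u(f)=\cO(\sigma_k)$ for all $u\in[s,t]$, which proves item~\eqref{it:S2}.

The first quantity in item~\eqref{it:S3} equals $\int I_t(\Gamma(\cdot,y))\otimes\gamma_s(y)\,dy$. It is $\cO(\sigma_k)$ by the bound on $I_t$ and~\eqref{eq:gamma}. The second is treated in the same way.

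The quantity in item~\eqref{it:S4} is $\iint I_t(y)\otimes I_t(y')\,\Gamma(y,y')\,dy\,dy'$. By It\^o's product rule it is the sum of
\[
\int_s^t\!\!\int\gamma_v(w)\otimes\Big[\int G(s,y;v,w)\,I_v(\Gamma(y,\cdot))\,dy\Big]\xi(dv,dw),
\]
of the same term with the two variables exchanged, and of
\[
\int_s^t\!\!\int\gamma_v(w)^{\otimes2}\,(G_{s,v}^{\otimes2}\Gamma)(w,w)\,dw\,dv .
\]
The square bracket is $\cO(\sigma_k)$ and $G_{s,v}^{\otimes2}\Gamma=\cO(1)$. Hence BDG and~\eqref{eq:gamma2} show that all three terms are $\cO(\sigma_k^2)$.
\end{proof}

\section{Regularity of the transition semigroup of the stochastic heat equation}\label{sec:regularity}

The function $U(t,f)=\E\varphi(g_t(f))$ is the generalized solution of the Kolmogorov equation of~\eqref{eq:SHE}. Since~\eqref{eq:SHE} is linear, its first derivative process is $G_{t,T}$ and its higher derivative processes vanish. The derivative formula of \cite[Theorem~3.3]{AHJK} therefore takes the form
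\[
U^{(j)}(t,f)(f_1,\dots,f_j)=\E\big[\varphi^{(j)}(g_t(f))\cdot g_t(f_1)\otimes\dots\otimes g_t(f_j)\big].
\]
We work directly with the right side and allow random arguments. Let $X$ and $\Gamma$ be random fields on $\R$ and $\R^j$. We call the pair $(X,\Gamma)$ \emph{admissible at time $t$} if both fields are $\cO(1)$ and the pair is independent of the noise in $[t,T]$. For such a pair we put
\begin{equation}
\cU_j(t,X,\Gamma)=\E\big[\varphi^{(j)}(g_t(X))\cdot g_t^{\otimes j}(\Gamma)\big].
\end{equation}
Then
\begin{equation}\label{eq:trivial}
|\cU_j(t,X,\Gamma)|\le C\sup|\varphi^{(j)}|\;\|g_t^{\otimes j}(\Gamma)\|_1 .
\end{equation}
The direction $\Gamma$ enters only through $g_t^{\otimes j}(\Gamma)$, and this is the weak norm we use. For example, the field $\bar\mu_k$ is pointwise of order $\sqrt\eps$, whereas by Lemma~\ref{lem:step} its weak norm is at most of order $\eps\tau_k^{-1/4}$.

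The next lemma improves~\eqref{eq:trivial} for approximate indicator functions. Fix a smooth function $\phi\colon\R\to[0,1]$ with $\phi=0$ on $(-\infty,-1]$, $\phi=1$ on $[1,\infty)$, and $\phi'>0$ on $(-1,1)$. For $r\in\R^d$ and $\theta>0$ put
\[
\varphi_{r,\theta}(u)=\prod_{i=1}^d\phi\big((u_i-r_i)/\theta\big).
\]

\begin{lemma}\label{lem:smoothing}
Let $x_1,\dots,x_d\in[-R,R]$ be distinct, and let $\nu^i=\delta_{x_i}$. Let $\kappa,\theta\in(0,1)$, $r\in[2\theta^\kappa,\infty)^d$, and $\varphi=\varphi_{r,\theta}$. Let $j\in\{1,\dots,4\}$, $t\in[0,T]$, and $\tau=T-t$. Let $(X,\Gamma)$ be admissible at time $t$, and put $F=g_t(X)$. Then
\begin{enumerate}[(i)]
\item\label{it:M1} we have
\[
|\cU_j(t,X,\Gamma)|\le\frac{C\,\|g_t^{\otimes j}(\Gamma)\|_{2/\kappa}}{\theta^{1+8\kappa}\,(\theta+\tau^{1/4})^{j-1}}\,\max_i\P(|F^i-r_i|\le\theta)^{1-\kappa}+C\theta^9,
\]
and
\item\label{it:M2} if $d=1$ and $t=0$, then $\E\varphi'(F)\le C\theta^{-3\kappa}$.
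\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\varphi^{(j)}|\le C\theta^{-j}$, and $\varphi^{(j)}(u)=0$ unless $|u_i-r_i|\le\theta$ for some $i$. By H\"older's inequality, this settles the cases where $\tau<\theta^4$ or $\theta$ is bounded away from $0$. So assume that $\tau\ge\theta^4$, and that $2\theta^\kappa\le|x_i-x_{i'}|$ for $i\ne i'$.

\emph{Step 1: shifts of the noise that rescale one component.} Put
\[
\tau_*=\min\{\tau,\theta^{4\kappa}\},\qquad\ell=\theta^{-\kappa}\sqrt{\tau_*}\le\theta^\kappa,\qquad\varsigma=\sqrt{\tau_*/(2\ell)} .
\]
Then $\theta^{3\kappa/2}\tau^{1/4}/C\le\varsigma\le1$. The boxes $Q_i=(T-\tau_*,T)\times(x_i-\ell,x_i+\ell)$ are disjoint. Hence the variables $\zeta_i=\xi(Q_i)/\sqrt{2\ell\tau_*}$ are independent and standard normal. Let $\mathcal D_i$ be the Malliavin derivative in the direction $\one_{Q_i}/\sqrt{2\ell\tau_*}$. By (G3) and (G1),
\[
\begin{split}
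\mathcal D_i\,g^{i'}_t(y)&=\frac{\varsigma}{\tau_*}\iint_{Q_i}G(t,y;v,w)\,G(v,w;T,x_{i'})\,dw\,dv\\
&=\varsigma\big(\one_{\{i=i'\}}\,g^{i'}_t(y)+e_{ii'}(y)\big),
\end{split}
\]
where
\[
|e_{ii'}(y)|\le\frac1{\tau_*}\int_{T-\tau_*}^T\int_{|w-x_{i'}|\ge\ell}G(t,y;v,w)\,G(v,w;T,x_{i'})\,dw\,dv .
\]
Since $p_u(w)=\sqrt2\,p_{2u}(w)e^{-w^2/(4u)}$, property (G2) yields, for all $q$ and $a$,
\begin{equation}\label{eq:tiny}
\int\|e_{ii'}(y)\|_q\,e^{a|y|}\,dy\le C\exp(-\theta^{-2\kappa}/4).
\end{equation}

\emph{Step 2: integration by parts.} Let $W$ be a component of $g_t^{\otimes j}(\Gamma)$ in which the factor $g^i_t$ occurs $l_i$ times. We also allow $W=1$, with $l_i=0$. Let $H$ be a polynomial, and let $\psi\in C^1(\R^d)$ be bounded with bounded gradient. Conditionally on $(X,\Gamma)$, apply the Gaussian integration by parts formula $\E[\mathcal D_i\Psi]=\E[\zeta_i\Psi]$ (see~\cite[Chapter~1]{Nua}) to $\Psi=\psi(F)\,W H(\zeta)$. This gives
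\[
\E\big[\big(F^i\partial_i\psi(F)+l_i\psi(F)\big)W H(\zeta)\big]=\varsigma^{-1}\E\big[\psi(F)\,W\,(\zeta_iH-\partial_iH)(\zeta)\big]+\mathrm{Err}.
\]
Here $\mathrm{Err}$ collects the terms that contain a factor $e_{ii'}$. By~\eqref{eq:tiny},
\[
|\mathrm{Err}|\le C\big(\sup|\psi|+\sup|\nabla\psi|\big)\,\|H(\zeta)\|_2\,\exp(-\theta^{-2\kappa}/4).
\]
Let $\alpha,\beta$ be multi-indices with $\alpha_i\ge1$, and let $\iota_i$ be the $i$-th unit vector. Choose $\psi(u)=u^{-\beta-\iota_i}\partial^{\alpha-\iota_i}\varphi(u)$. This is allowed because all $u_{i'}\ge\theta^\kappa$ on the support of $\varphi$. Since $u_i\partial_i\psi=u^{-\beta}\partial^\alpha\varphi-(\beta_i+1)\psi$, we obtain
\begin{equation}\label{eq:IBP}
\E\big[F^{-\beta}\partial^\alpha\varphi(F)\,W H(\zeta)\big]=\E\big[F^{-\beta-\iota_i}\partial^{\alpha-\iota_i}\varphi(F)\,W\tilde H(\zeta)\big]+\mathrm{Err},
\end{equation}
with $\tilde H=(\beta_i+1-l_i)H+\varsigma^{-1}(\zeta_iH-\partial_iH)$.

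\emph{Step 3: conclusion.} The quantity $\cU_j$ is a finite sum of terms $\E[\partial^\alpha\varphi(F)W]$ with $|\alpha|=j$. Apply~\eqref{eq:IBP} $j-1$ times to each of them, starting from $\beta=0$ and $H=1$. All norms that occur in the error terms are bounded by powers of $1/\theta$, so these terms total at most $C\theta^9$. What remains is $\E[F^{-\beta}\partial_i\varphi(F)\,W H(\zeta)]$ for some $i$, with $|\beta|=j-1$. Here
\[
|F^{-\beta}\partial_i\varphi(F)|\le C\theta^{-1-\kappa(j-1)}\one_{\{|F^i-r_i|\le\theta\}},\qquad\|H(\zeta)\|_{2/\kappa}\le C\varsigma^{1-j}.
\]
Moreover, $\theta^{-\kappa}\varsigma^{-1}\le C\theta^{-5\kappa/2}\tau^{-1/4}$, $\tau^{1/4}\ge\theta$, and $j-1\le3$. H\"older's inequality with exponents $2/\kappa$, $2/\kappa$, and $1/(1-\kappa)$ now proves item~\eqref{it:M1}. A single application of~\eqref{eq:IBP} with $W=1$ proves item~\eqref{it:M2}.
\end{proof}

\begin{corollary}\label{cor:anti}
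Let $f$ be a positive random field, independent of $\xi$, with $f=\cO(1)$ and $1/f=\cO(1)$. Let $y\in[-R,R]$ and $F=G_{0,T}f(y)$. Then
\begin{enumerate}[(i)]
\item\label{it:A1} $F=\cO(1)$ and $1/F=\cO(1)$, and
\item\label{it:A2} for every $\kappa\in(0,1)$ and every interval $I$ we have $\P(F\in I)\le C|I|^{1-\kappa}$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first bound is contained in Lemma~\ref{lem:step}. Jensen's inequality gives $F^{-q}\le\int_0^1(G(0,w;T,y)f(w))^{-q}\,dw$, so the second follows from (G2).

For item~\eqref{it:A2} we may assume that $I$ has center $r$ and length $\theta\in(0,1)$. If $r<2\theta^\kappa$, then $\P(F\in I)\le\P(F\le3\theta^\kappa)\le C\theta$ by item~\eqref{it:A1}. If $r\ge2\theta^\kappa$, then $\one_I\le C\theta\varphi_{r,\theta}'$, and item~\eqref{it:M2} of Lemma~\ref{lem:smoothing} gives $\P(F\in I)\le C\theta^{1-3\kappa}$. Now replace $\kappa$ by $\kappa/3$.
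\end{proof}

\section{Consistency of the exclusion process in weak norms}

This section contains all the estimates that are specific to the particle system.

\begin{lemma}\label{lem:apriori}
For $0\le s\le t\le T$, $k<n$, and $v\in(0,T]$ we have that
\begin{enumerate}[(i)]
\item\label{it:P1} $Z_t=\cO(1)$, $Y_t=\cO(1)$, $D_t=\cO(\sqrt\eps)$, and $D_t=\tilde D_t'$ for a field $\tilde D_t=\cO(\sqrt\eps\,\omega)$,
\item\label{it:P2} $Y_t-P_{t-s}Y_s=\cO((t-s)^{1/4}+\sqrt\eps)$ and
\[
Z_t(y)-Z_s(y')=\cO\big(|y-y'|^{1/2}+(t-s)^{1/4}+\sqrt\eps\big),
\]
\item\label{it:P3} $g_{t_{k+1}}(\mu_k)=\cO(\sigma_k)$, and
\item\label{it:P4} $\E[D_T\mid\cF_{T-v}]=\cO(\eps v^{-1/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $q\ge2$ and the corresponding $a$ from~\eqref{eq:init}. Put
\[
\Phi(t)=\sup_{s\le t}\sup_ye^{-a|y|}\|Z_s(y)\|_q .
\]
Since $Z_t(x)\le Z_0(x)\exp(2\lambda N^+_t(x)+Ct/\eps)$, the number $\Phi(T)$ is finite. It is bounded uniformly as long as $\eps$ stays away from $0$.

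\emph{Step 1: the field $D$.} As $Z_t''=\sum_x\eps\Delta_\eps Z_t(x)\delta_x$, equation~\eqref{eq:Gartner} reads
\[
dZ_t=\tfrac12Z_t''\,dt+\tfrac12\sum_x\Delta_\eps Z_t(x)(\chi_x-\eps\delta_x)\,dt+\sum_x\chi_x\,dM_t(x).
\]
Let $\psi$ be the compactly supported primitive of $\chi_0-\eps\delta_0$. It is odd, supported in $[-\eps,\eps]$, and bounded by $\eps$. Put $\psi_u=P_u\psi$. Duhamel's formula gives $D_t=\tilde D_t'$, where
\[
\tilde D_t=\tfrac12\int_0^tA_{t-s,s}\,ds,\qquad A_{u,s}(y)=\sum_x\Delta_\eps Z_s(x)\,\psi_u(y-x).
\]
Since $\sum_x|\psi(\cdot-x)|\le2\eps$ and $\int\psi=0$, we have
\begin{align}
\sum_x|\psi_u^{(l)}(y-x)|\,e^{a|x|}&\le C\eps\,u^{-l/2}e^{a|y|}&&(u\le\eps^2,\ l=0,1),\label{eq:psi1}\\
|\psi_u^{(l)}(z)|&\le C\eps^3u^{-(l+1)/2}p_{2u}(z)&&(u\ge\eps^2,\ l=0,1,2).\label{eq:psi2}
\end{align}
For $u\le\eps^2$ we combine~\eqref{eq:psi1} with the bound on $\Delta_\eps Z$ in~\eqref{eq:pathwise}. For $u\ge\eps^2$ we sum by parts once and combine~\eqref{eq:psi2} with the bound on $Z'$. This yields, for $l=0,1$,
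\begin{equation}\label{eq:A}
\|A^{(l)}_{u,s}(y)\|_q\le C\Phi(s)e^{a|y|}\cdot
\begin{cases}
\eps^{-1/2}u^{-l/2}&\text{if }u\le\eps^2,\\
\eps^{3/2}u^{-1-l/2}&\text{if }u\ge\eps^2.
\end{cases}
\end{equation}
Integration in $u$ gives
\begin{equation}\label{eq:D}
\|D_t(y)\|_q\le C\sqrt\eps\,\Phi(t)e^{a|y|},\qquad\|\tilde D_t(y)\|_q\le C\sqrt\eps\,\omega\,\Phi(t)e^{a|y|}.
\end{equation}

\emph{Step 2: items~\eqref{it:P1} and~\eqref{it:P2}.} Item~\eqref{it:K2} of Lemma~\ref{lem:Poisson}, applied to the heat kernel, shows that
\begin{equation}\label{eq:Yincr}
\|Y_t(y)-P_{t-s}Y_s(y)\|_q^2\le Ce^{2a|y|}\Big(\int_s^t(t-u)^{-1/2}\Phi(u)^2\,du+\eps\,\Phi(t)^2\Big).
\end{equation}
Take $s=0$, add~\eqref{eq:D}, and use that $\Phi$ is nondecreasing. We obtain
\[
\Phi(t)^2\le C+C\int_0^t(t-u)^{-1/2}\Phi(u)^2\,du+C\eps\,\Phi(t)^2 .
\]
For small $\eps$ the last term can be absorbed, and the singular Gronwall lemma gives $\Phi(T)\le C$. Together with~\eqref{eq:D} and~\eqref{eq:Yincr}, this proves item~\eqref{it:P1} and the first part of item~\eqref{it:P2}.

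Splitting the time integral at $u=|y-y'|^2$ shows that
\[
\int_0^T\!\!\int\big(p_u(y-w)-p_u(y'-w)\big)^2e^{2a|w|}\,dw\,du\le C|y-y'|\,e^{2a(|y|+|y'|)} .
\]
Hence Lemma~\ref{lem:Poisson} and~\eqref{eq:init} give $Y_t(y)-Y_t(y')=\cO(|y-y'|^{1/2}+\sqrt\eps)$. In particular, $P_{t-s}Y_s-Y_s=\cO((t-s)^{1/4}+\sqrt\eps)$. Since $Z=Y+\cO(\sqrt\eps)$, item~\eqref{it:P2} follows.

\emph{Step 3: item~\eqref{it:P3}.} Apply item~\eqref{it:K2} of Lemma~\ref{lem:Poisson} on $[t_k,t_{k+1}]$ with $\gamma=\gamma^{t_{k+1}}$. By~\eqref{eq:gamma2} the first term is at most $C\sigma_k$. By~\eqref{eq:gamma} the second is at most $C\sqrt\eps\min\{1,\eps\tau_{k+1}^{-1/2}\}$. For $k=n-1$ this is at most $C\sqrt\eps\le C\sigma_k$. For $k<n-1$ we have $\tau_{k+1}\ge\tau_k/2$, so it is at most $C\eps\tau_k^{-1/4}\le C\sigma_k$.

\emph{Step 4: item~\eqref{it:P4}.} By item~\eqref{it:P1} we may assume that $v\ge2\eps^2$. Recall that $D_T=\frac12\int_0^TA'_{u,T-u}\,du$. By~\eqref{eq:A}, the range $u\ge v/2$ contributes $\cO(\eps^{3/2}v^{-1/2})$.

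Let $u\le v/2$. By~\eqref{eq:Gartner},
\[
\E[Z_{T-u}(x)\mid\cF_{T-v}]=\E'Z_{T-v}\big(x+\eps(N_1-N_2)\big),
\]
where $\E'$ averages over independent Poisson variables $N_1,N_2$ with mean $m=(v-u)/(2\eps^2)$. Every function $f$ of at most exponential growth satisfies
\[
\E'[f(N_1+1)-f(N_1)]=\E'[f(N_1)(N_1-m)/m].
\]
We use this identity for one of the two differences in $\Delta_\eps$, and the bound $Z'=\cO(\eps^{-1/2})$ for the other. The Cauchy--Schwarz inequality then gives
\[
\E[\Delta_\eps Z_{T-u}(x)\mid\cF_{T-v}]=\cO(\eps^{-3/2}m^{-1/2})=\cO(\eps^{-1/2}v^{-1/2}).
\]
By~\eqref{eq:psi1} and~\eqref{eq:psi2} with $l=1$, the range $u\le v/2$ therefore contributes at most the order
\[
\eps^{-1/2}v^{-1/2}\int_0^{v/2}\min\{\eps u^{-1/2},\eps^2u^{-1}\}\,du\le C\eps^{3/2}v^{-1/2}\big(1+\log(v/\eps^2)\big).
\]
Both contributions are $\cO(\eps v^{-1/4})$, because $v\ge2\eps^2$.
\end{proof}

\begin{lemma}[The covariance defect]\label{lem:defect}
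For all $k\le n$ we have $\Omega_k=\cO(\omega)$.
\end{lemma}

\begin{proof}
Fix $t=t_k$ and $y_1,y_2\in\R$, and put $\bar y=(y_1+y_2)/2$. Throughout the proof we write $u=t-s$. Define
\[
\begin{split}
K_u(w)&=p_u(y_1-w)\,p_u(y_2-w)=p_{2u}(y_1-y_2)\,p_{u/2}(w-\bar y),\\
\bar K_u(w)&=u^{-1/2}p_{4u}(w-\bar y).
\end{split}
\]
At all points within distance $\sqrt u$ of $w$,
\begin{equation}\label{eq:K}
K_u+\sqrt u\,|K_u'|+u\,|K_u''|+u\,|\partial_uK_u|\le C\bar K_u(w).
\end{equation}

\emph{Step 1: reduction to a time integral.} Put
\[
L_s=\eps^{-1}\sum_xb_s(x)\,P_u\chi_x(y_1)\,P_u\chi_x(y_2)-\int K_u(w)\,Y_s(w)^2\,dw .
\]
Since $\eps^{-1}P_u\chi_x\le u^{-1/2}$ and $\sum_x\chi_x=1$, we have $L_s=\cO(u^{-1/2})$.

By~\eqref{eq:Omega}, $\Omega_k=\sum_{j<k}P^{\otimes2}_{t-t_{j+1}}\Lambda_j$. The It\^o isometries for $M$ and $\xi$ show that the $j$-th summand, evaluated at $(y_1,y_2)$, equals
\[
\E\Big[\int_{t_j}^{t_{j+1}}\Big(L_s+\int K_u(w)\big(Y_s(w)^2-(G_{t_j,s}Y_{t_j}(w))^2\big)\,dw\Big)ds\;\Big|\;\cF_{t_j}\Big].
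\]
The fields $Y_s$ and $G_{t_j,s}Y_{t_j}$ both have conditional mean $P_{s-t_j}Y_{t_j}$. By Lemmas~\ref{lem:step} and~\ref{lem:apriori}, both differ from it by $\cO(\sqrt\eps)$. Their conditional second moments therefore differ by $\cO(\eps)$, and
\[
\Omega_k(y_1,y_2)=\sum_{j<k}\E\Big[\int_{t_j}^{t_{j+1}}L_s\,ds\;\Big|\;\cF_{t_j}\Big]+\cO(\eps).
\]
The $j$-th integral is $\cO(h(t-t_j)^{-1/2})$. By Burkholder's inequality, dropping the conditional expectations changes the sum by $\cO(\sqrt{h\log(n+1)})=\cO(\omega)$. The range $u\le\eps^2$ contributes $\cO(\eps)$. It remains to show, for $t>\eps^2$, that
\begin{equation}\label{eq:goal}
\int_0^{t-\eps^2}L_s\,ds=\cO(\omega).
\end{equation}

\emph{Step 2: passing to the lattice.} Let $u\ge\eps^2$. Then
\[
\begin{split}
\big|P_u\chi_x(y_1)P_u\chi_x(y_2)-\eps^2K_u(x)\big|&\le C\eps^3u^{-1/2}\bar K_u(x),\\
\Big|\int K_u\chi_x-\eps K_u(x)\Big|&\le C\eps^2u^{-1/2}\bar K_u(x).
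\end{split}
\]
The first bound shows that the first term of $L_s$ equals $\eps\sum_xK_u(x)b_s(x)+\cO(\eps/u)$.

For the second term write $Y^2=Z^2-2ZD+D^2$. By Lemma~\ref{lem:apriori}, $D^2=\cO(\eps)$. By~\eqref{eq:pathwise}, $Z^2=\sum_xZ(x)^2\chi_x+\cO(\eps)$. Furthermore,
\[
\int K_uZ_sD_s=-\int(K_uZ_s)'\,\tilde D_s=\cO\big((\eps^{-1/2}u^{-1/2}+u^{-1})\sqrt\eps\,\omega\big).
\]
Since $\sqrt\eps\,\omega\le C\eps$, we conclude that
\begin{equation}\label{eq:L1}
L_s=\eps\sum_xK_u(x)\big(b_s(x)-Z_s(x)^2\big)+\cO(\omega u^{-1/2}+\eps/u).
\end{equation}

Next write $z=Z_s(x)$ and $z_\pm=Z_s(x\pm\eps)$, and put
\[
S_s(x)=\tfrac12\big((z_+-z)^2+(z_--z)^2\big).
\]
The ratios $z_\pm/z$ belong to $\{e^\lambda,e^{-\lambda}\}$, so $S_s(x)=(\cosh\lambda-1)\,z(z_++z_-)$. We also have $z(z_++z_-)=2z^2+\frac12\eps^2\Delta_\eps(Z_s^2)(x)-S_s(x)$. Hence
\[
\eps^{-1}S_s=c_\eps\big(Z_s^2+\tfrac14\eps^2\Delta_\eps(Z_s^2)\big),\qquad c_\eps=\frac{2(\cosh\lambda-1)}{\eps\cosh\lambda}=1+O(\eps).
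\]
Summation by parts and~\eqref{eq:K} give
\[
\eps\sum_xK_u(x)\,\eps^2\Delta_\eps(Z_s^2)(x)=\cO(\eps^2u^{-3/2})=\cO(\eps/u).
\]
Thus~\eqref{eq:L1} becomes
\begin{equation}\label{eq:L2}
L_s=\eps\sum_xK_u(x)\big(b_s(x)-\eps^{-1}S_s(x)\big)+\cO(\omega u^{-1/2}+\eps/u).
\end{equation}
The integral of the error term over $u\in[\eps^2,T]$ is $\cO(\omega)$.

\emph{Step 3: cancellation on a dyadic block.} Split $[0,t-\eps^2]$ into at most $C\log(1/\eps)$ intervals $[s_0,s_1]$ with $t-s_0\le2(t-s_1)$. On such an interval put
\[
c=Z_{s_0}(\bar y),\qquad\Theta_s(x)=(Z_s(x)-c)^2 .
\]
We have $(Z_s-c)\Delta_\eps Z_s=\frac12\Delta_\eps\Theta_s-\eps^{-2}S_s$. So It\^o's formula and~\eqref{eq:Gartner} give
\[
d\Theta_s=\big(\tfrac12\Delta_\eps\Theta_s+\eps^{-1}(b_s-\eps^{-1}S_s)\big)ds+\sum_\pm V^\pm_s\,d\tilde N^\pm_s,
\]
where $V^\pm_s=2(Z_{s-}-c)J^\pm_s+(J^\pm_s)^2$. Multiply by $\eps K_u(x)$, sum over $x$, and integrate by parts in time and space. This yields
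\begin{equation}\label{eq:block}
\begin{split}
&\frac1\eps\int_{s_0}^{s_1}\eps\sum_xK_u\,(b_s-\eps^{-1}S_s)\,ds=\Big[\eps\sum_xK_u\Theta_s\Big]_{s=s_0}^{s=s_1}\\
&\qquad+\int_{s_0}^{s_1}\eps\sum_x\big(\partial_uK_u-\tfrac12\Delta_\eps K_u\big)\Theta_s\,ds-\sum_{x,\pm}\int_{s_0}^{s_1}\eps K_uV^\pm_s\,d\tilde N^\pm_s .
\end{split}
\end{equation}
On the block we have $s-s_0\le u$ and $\eps^2\le u$. Hence item~\eqref{it:P2} of Lemma~\ref{lem:apriori} and~\eqref{eq:pathwise} give
\[
\Theta_s(x)=\cO(|x-\bar y|+\sqrt u),\qquad V^\pm_s(x)=\cO\big(\sqrt\eps\,(|x-\bar y|+\sqrt u)^{1/2}\big).
\]
In particular, $\eps\sum_x\bar K_u\Theta_s=\cO(1)$. By~\eqref{eq:K} and $\int_{s_0}^{s_1}ds/u\le\log2$, the first two terms on the right of~\eqref{eq:block} are $\cO(1)$. To the last term we apply item~\eqref{it:K1} of Lemma~\ref{lem:Poisson}. Up to a factor $Ce^{a|\bar y|}$, the two quantities in that bound are at most
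\[
\Big(\int_{s_0}^{s_1}\frac{ds}u\Big)^{1/2}\le1\qquad\text{and}\qquad\sup_{s\in[s_0,s_1]}\eps^{3/2}u^{-3/4}\le1 .
\]
So the right side of~\eqref{eq:block} is $\cO(1)$, and each block contributes $\cO(\eps)$ to the integral of the main term in~\eqref{eq:L2}. Summing over the blocks proves~\eqref{eq:goal}.
\end{proof}

\section{Convergence rates for the exclusion process}

We interpolate between the two evolutions by means of
\begin{equation}
F_k=g_{t_k}(Y_{t_k}),\qquad k\in\{0,\dots,n\}.
\end{equation}
Thus $F_k$ uses the noise of the particle system up to time $t_k$ and white noise afterwards. In particular, $F_0=\nu(\cZ^\eps_T)$ and $F_n=\nu(Y_T)$.

\begin{lemma}\label{lem:expansion}
Let $\varphi\in C^4(\R^d)$ have bounded derivatives of orders $1$ to $4$, and let $m\in\{0,\dots,n\}$. Then
\begin{equation}\label{eq:expansion}
\E\varphi(F_m)-\E\varphi(F_0)=\tfrac12\,\cU_2(t_m,Y_{t_m},\Omega_m)+\sum_{k<m}\int_0^1\mathcal R_k(\vartheta)\,d\vartheta,
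\end{equation}
where $\mathcal R_k(\vartheta)$ is a sum of six terms $\cU_j(t_{k+1},X,\Gamma)$. In each of them, $(X,\Gamma)$ is admissible at time $t_{k+1}$ and does not depend on $\varphi$, we have $g_{t_{k+1}}(X)-F_k=\cO(\sqrt\eps)$, and either
\begin{enumerate}[(a)]
\item\label{it:a} $j=3$ and $g_{t_{k+1}}^{\otimes3}(\Gamma)=\cO(\sigma_k^3)$, or
\item\label{it:b} $j\in\{2,3,4\}$ and $g_{t_{k+1}}^{\otimes j}(\Gamma)=\cO(\omega\sigma_k^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k<n$. Write $g=g_{t_{k+1}}$ and $A=g(P_hY_{t_k})$. By (G1) we have $g_{t_k}=g\circ(P_h+\cN_k)$, and hence
\[
F_{k+1}=A+g(\mu_k),\qquad F_k=A+g(\bar\mu_k).
\]
Lemmas~\ref{lem:step} and~\ref{lem:apriori} show that $g(\mu_k)$ and $g(\bar\mu_k)$ are $\cO(\sigma_k)$. Let $\mathcal A$ be the $\sigma$-algebra generated by $\cF_{t_k}$ and the noise after time $t_{k+1}$. Then $g$, $A$, $\Omega_k$, and $\Omega_{k+1}$ are $\mathcal A$-measurable. Conditionally on $\mathcal A$, both $\mu_k$ and $\cN_k$ are centered, and $\mu_k\otimes\mu_k-\bar\mu_k\otimes\bar\mu_k$ has mean $\Lambda_k$.

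Taylor's formula at $A$ therefore gives
\begin{equation}\label{eq:T1}
\begin{split}
\E\varphi(F_{k+1})-\E\varphi(F_k)&=\tfrac12\E\big[\varphi''(A)\cdot g^{\otimes2}(\Lambda_k)\big]\\
&\quad+\tfrac12\int_0^1(1-\vartheta)^2\,\E\big[\varphi'''(A+\vartheta g(\mu_k))\cdot g(\mu_k)^{\otimes3}\big]d\vartheta\\
&\quad-\tfrac12\int_0^1(1-\vartheta)^2\,\E\big[\varphi'''(A+\vartheta g(\bar\mu_k))\cdot g(\bar\mu_k)^{\otimes3}\big]d\vartheta .
\end{split}
\end{equation}
The two remainders are of type~\eqref{it:a}.

The first term on the right is the consistency error. We cancel it with the corrector $c_k=\cU_2(t_k,Y_{t_k},\Omega_k)$. A second application of Taylor's formula gives
\begin{equation}\label{eq:T2}
\begin{split}
c_{k+1}&=\E\big[\varphi''(A)\cdot g^{\otimes2}(\Omega_{k+1})\big]\\
&\quad+\int_0^1(1-\vartheta)\,\E\big[\varphi^{(4)}(A+\vartheta g(\mu_k))\cdot g(\mu_k)^{\otimes2}\otimes g^{\otimes2}(\Omega_{k+1})\big]d\vartheta .
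\end{split}
\end{equation}
By Lemma~\ref{lem:defect}, the remainder is of type~\eqref{it:b}.

To expand $c_k$, put
\[
Q(\vartheta)=g^{\otimes2}\big((P_h+\vartheta\cN_k)^{\otimes2}\Omega_k\big),\qquad\Psi(\vartheta)=\varphi''(A+\vartheta g(\bar\mu_k))\cdot Q(\vartheta).
\]
Then $c_k=\E\Psi(1)$. Moreover, $\E\Psi'(0)=0$, because $\Psi'(0)$ is linear in $\cN_k$ with $\mathcal A$-measurable coefficients. Hence
\begin{equation}\label{eq:T3}
c_k=\E\big[\varphi''(A)\cdot g^{\otimes2}(P_h^{\otimes2}\Omega_k)\big]+\int_0^1(1-\vartheta)\,\E\Psi''(\vartheta)\,d\vartheta .
\end{equation}
With all derivatives of $\varphi$ evaluated at $A+\vartheta g(\bar\mu_k)$, we have
\[
\Psi''=\varphi^{(4)}\cdot g(\bar\mu_k)^{\otimes2}\otimes Q+2\,\varphi'''\cdot g(\bar\mu_k)\otimes Q'+\varphi''\cdot Q'' .
\]
Lemma~\ref{lem:step}, applied to $\Omega_k/\omega$, shows that $Q=\cO(\omega)$, $Q'=\cO(\omega\sigma_k)$, and $Q''=\cO(\omega\sigma_k^2)$. So these three terms are of type~\eqref{it:b}.

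By~\eqref{eq:Omega}, the main terms of~\eqref{eq:T1}--\eqref{eq:T3} cancel in
\[
\E\varphi(F_{k+1})-\E\varphi(F_k)-\tfrac12(c_{k+1}-c_k).
\]
In the six remaining terms, $X$ equals $P_hY_{t_k}+\vartheta\mu_k$ or $P_hY_{t_k}+\vartheta\bar\mu_k$. Thus $g(X)-F_k=\cO(\sigma_k)=\cO(\sqrt\eps)$. The fields $X$ and $\Gamma$ are built from $\mu_k$, $Y_{t_k}$, $\Omega_k$, $\Omega_{k+1}$, and $\cN_k$, so the pairs are admissible. Summing over $k<m$ and using $c_0=0$ gives~\eqref{eq:expansion}.
\end{proof}

\begin{theorem}\label{thm:smooth}
Let $\nu$ and $\varphi$ be as in item~\eqref{it:smooth} of Theorem~\ref{thm:intro}. Then
\[
\big|\E\varphi(\nu(Z_T))-\E\varphi(\nu(\cZ^\eps_T))\big|\le C\omega .
\]
\end{theorem}

\begin{proof}
We have
\[
\sum_{k<n}\sigma_k^2\le\int_0^T\tau^{-1/2}\,d\tau\le C,\qquad\sum_{k<n}\sigma_k^3\le\sqrt h\int_0^T\tau^{-3/4}\,d\tau\le C\eps .
\]
So Lemma~\ref{lem:expansion}, Lemma~\ref{lem:defect}, and~\eqref{eq:trivial} give $|\E\varphi(F_n)-\E\varphi(F_0)|\le C\omega$.

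It remains to replace $F_n=\nu(Y_T)$ by $\nu(Z_T)=F_n+\nu(D_T)$. Since $D_T=\cO(\sqrt\eps)$, it suffices by Taylor's formula to prove that
\begin{equation}\label{eq:last}
\big|\E[\varphi'(F_n)\cdot\nu(D_T)]\big|\le C\omega .
\end{equation}
Put $v_i=2^{-i}T$, and let $l\ge0$ be the first index with $v_l\le\eps^2$. The vector $W_i=\nu(P_{v_i}Y_{T-v_i})$ is $\cF_{T-v_i}$-measurable. By item~\eqref{it:P2} of Lemma~\ref{lem:apri}, $F_n-W_i=\cO(v_i^{1/4})$ for $i\le l$. Write
\[
\varphi'(F_n)=\varphi'(W_0)+\sum_{i=1}^l\big(\varphi'(W_i)-\varphi'(W_{i-1})\big)+\big(\varphi'(F_n)-\varphi'(W_l)\big).
\]
The last term is $\cO(\sqrt\eps)$, so it contributes at most $C\eps$ to~\eqref{eq:last}. In the other terms we condition on $\cF_{T-v_i}$ and use item~\eqref{it:P4} of Lemma~\ref{lem:apriori}. Each of them contributes at most $Cv_i^{1/4}\cdot\eps v_i^{-1/4}=C\eps$. Since $l\le C\log(1/\eps)$, this proves~\eqref{eq:last}.
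\end{proof}

\begin{theorem}\label{thm:BE}
Let $x_1,\dots,x_d\in[-R,R]$ be distinct. Let $f=f^\eps$ be a positive random field, independent of $\xi$, with $f=\cO(1)$, $1/f=\cO(1)$, and $f-Z_0=\cO(\sqrt\eps\log(1/\eps))$. Then
\begin{enumerate}[(i)]
\item\label{it:B1} for every $\kappa>0$,
\[
\sup_{v\in\R^d}\big|\P(\forall i\colon Z_T(x_i)\le v_i)-\P(\forall i\colon G_{0,T}f(x_i)\le v_i)\big|\le C\eps^{1/2-\kappa},
\]
and
\item\label{it:B2} $\sup_{v\in\R}|\P(Z_T(0)\le v)-\P(G_{0,T}f(0)\le v)|\ge\sqrt\eps/C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\nu^i=\delta_{x_i}$, $\kappa\in(0,1/16)$, and $\theta=\eps^{1/2-4\kappa}$. We prove item~\eqref{it:B1} with $5\kappa$ in place of $\kappa$, and for this we may assume that $\eps$ is small. Note that $h\le\theta^4$ and $n\theta^9\le C\theta$. By Markov's inequality, every random vector $V=\cO(\sqrt\eps\log(1/\eps))$ satisfies
\begin{equation}\label{eq:Markov}
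\P(|V|>\theta)\le C\theta .
\end{equation}
The quantity to be estimated is
\[
\delta=\max_{m\le n}\;\sup_{v\in[-\infty,\infty)^d}\big|\P(F_m>v)-\P(F_0>v)\big|\le1 .
\]
Since entries of $v$ may equal $-\infty$, it also controls the marginal laws.

\emph{Step 1: approximate indicators.} Let $\varphi=\varphi_{r,\theta}$ with $r\in[2\theta^\kappa,\infty)^d$, and consider any term $\cU_j(t,X,\Gamma)$ in~\eqref{eq:expansion}. The vector $F=g_t(X)$ differs from one of the $F_k$ by $\cO(\sqrt\eps)$. By~\eqref{eq:Markov}, the definition of $\delta$, and Corollary~\ref{cor:anti},
\[
\P(|F^i-r_i|\le\theta)\le\P(|F_k^i-r_i|\le2\theta)+C\theta\le C(\theta^{1-\kappa}+\delta).
\]
It follows that
\[
\max_i\P(|F^i-r_i|\le\theta)^{1-\kappa}\le C\theta^{-2\kappa}(\theta+\delta).
\]
We insert this into item~\eqref{it:M1} of Lemma~\ref{lem:smoothing} and use that $\theta+\tau_k^{1/4}\le2(\theta+\tau_{k+1}^{1/4})\le C$. Lemmas~\ref{lem:expansion} and~\ref{lem:defect} then give
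\[
\begin{split}
&|\E\varphi(F_m)-\E\varphi(F_0)|\\
&\quad\le C\,\frac{\theta+\delta}{\theta^{1+10\kappa}}\bigg(\frac\omega\theta+\sum_{k<n}\frac{\sigma_k^3}{(\theta+\tau_k^{1/4})^2}+\sum_{k<n}\frac{\omega\,\sigma_k^2}{(\theta+\tau_k^{1/4})^3}\bigg)+C\theta .
\end{split}
\]
The two sums are at most
\[
\sqrt h\int_0^\infty\frac{\tau^{-3/4}\,d\tau}{(\theta+\tau^{1/4})^2}=\frac{4\sqrt h}\theta\qquad\text{and}\qquad\omega\int_0^\infty\frac{\tau^{-1/2}\,d\tau}{(\theta+\tau^{1/4})^3}=\frac{2\omega}\theta .
\]
Moreover, $\sqrt h\le C\omega$, and $\omega\theta^{-2-10\kappa}\le\eps^{3\kappa}\log(1/\eps)$ tends to $0$. For small $\eps$ we therefore have, uniformly in $m$ and $r$,
\begin{equation}\label{eq:eta}
|\E\varphi_{r,\theta}(F_m)-\E\varphi_{r,\theta}(F_0)|\le\eta:=\tfrac14\delta+C\theta .
\end{equation}

\emph{Step 2: closing the estimate.} Let $e=(1,\dots,1)$ and $v_*=3\theta^\kappa e$. For $v\ge v_*$ we have
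\[
\varphi_{v+\theta e,\theta}(u)\le\one_{\{u>v\}}\le\varphi_{v-\theta e,\theta}(u).
\]
So~\eqref{eq:eta} and item~\eqref{it:A2} of Corollary~\ref{cor:anti} give
\[
|\P(F_m>v)-\P(F_0>v)|\le\eta+C\theta^{1-\kappa}.
\]
By item~\eqref{it:A1} of that corollary, $1-\P(F_0>v_*)\le C\theta$. Hence $1-\P(F_m>v_*)\le\eta+C\theta^{1-\kappa}$ for all $m$.

Replacing a general $v$ by its componentwise maximum with $v_*$ thus lowers both $\P(F_m>v)$ and $\P(F_0>v)$ by at most $\eta+C\theta^{1-\kappa}$. We conclude that
\[
\delta\le2\eta+C\theta^{1-\kappa}\le\tfrac12\delta+C\theta^{1-\kappa},\qquad\text{so that}\qquad\delta\le C\theta^{1-\kappa}\le C\eps^{1/2-5\kappa}.
\]

Finally, $\nu(Z_T)-F_n=\cO(\sqrt\eps)$ and $g_0(f)-F_0=\cO(\sqrt\eps\log(1/\eps))$. By~\eqref{eq:Markov} and Corollary~\ref{cor:anti}, both $\P(\nu(Z_T)>v)$ and $\P(g_0(f)>v)$ lie within $\delta+C\theta^{1-\kappa}$ of $\P(F_0>v)$, for all $v\in[-\infty,\infty)^d$. Item~\eqref{it:B1} follows by inclusion and exclusion.

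\emph{Step 3: the lower bound.} By~\eqref{eq:Z}, the variable $\log Z_T(0)$ takes values in a deterministic translate of $\lambda\Z$. By Corollary~\ref{cor:anti}, the law of $\log G_{0,T}f(0)$ has no atoms, and it gives mass at least $1/2$ to an interval that does not depend on $\eps$. This interval meets at most $C/\lambda$ of the open gaps of the lattice. One of these gaps therefore has mass at least $\lambda/(2C)$, while it has mass zero under the law of $\log Z_T(0)$. This proves item~\eqref{it:B2}.
\end{proof}

The choice $f=Z_0$ gives items~\eqref{it:BE} and~\eqref{it:lower} of Theorem~\ref{thm:intro}, and Theorem~\ref{thm:smooth} is item~\eqref{it:smooth}. The remaining item is the following corollary.

\begin{corollary}\label{cor:examples}
Flat and stationary initial data satisfy~\eqref{eq:init}. The conclusions of Theorem~\ref{thm:BE} hold
\begin{enumerate}[(i)]
\item for flat data with $f=1$, and
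\item for stationary data with $f=e^B$, where $B$ is a two-sided standard Brownian motion independent of $\xi$.
\end{enumerate}
\end{corollary}

\begin{proof}
For flat data we have $1\le Z_0\le e^\lambda$. This gives~\eqref{eq:init} and $Z_0-1=\cO(\sqrt\eps)$.

For stationary data we have $\E Z_0(x)^{\pm q}\le e^{q^2|x|/2}$ for $x\in\eps\Z$. The second line of~\eqref{eq:init} follows from Khintchine's inequality and the bound $|e^u-e^v|\le|u-v|(e^u+e^v)$.

By the theorem of Koml\'os et al.~\cite{KMT}, a simple random walk $S$ and a Brownian motion $W$ can be coupled so that, with a universal constant $c$,
\[
\P\Big(\max_{j\le m}|S_j-W_j|>c\log m+z\Big)\le c\,e^{-z/c}\qquad\text{for all }m\in\N,\ z\ge0 .
\]
Apply this on both half-lines and put $B(y)=\lambda W_{y/\eps}$. Then
\[
\log Z_0(x)-B(x)=\cO(\sqrt\eps\log(1/\eps))\qquad\text{for }x\in\eps\Z .
\]
Between neighboring lattice points, both $\log Z_0$ and $B$ vary by $\cO(\sqrt\eps)$. Hence $f=e^B$ satisfies the hypotheses of Theorem~\ref{thm:BE}. The conclusions of that theorem involve only the laws of the two fields, so they do not depend on the coupling.
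\end{proof}

\end{document}
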